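\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\ind}{\mathbf 1}
\newcommand{\df}[1]{\textbf{\boldmath #1}}

\title{Finite dependence beyond quantum algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that locally checkable problems distinguish between distributed
quantum algorithms and processes of bounded dependence.  We construct a
locally checkable labeling problem that can be solved on all $n$-vertex
inputs by a non-signaling process with dependence range $O(n^{\alpha})$,
but for which quantum algorithms need $\Omega(n^{\beta})$ rounds, where
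$\beta>\alpha$.  If the process need only be non-signaling, the gap widens
to polylogarithmic versus $n^{1-\delta}$, for any $\delta>0$.  The lower
bounds allow constant error probability and arbitrary prior entanglement.
Thus causality and independence, the standard tools for bounding
distributed quantum algorithms, do not determine their complexity.
\end{abstract}

\maketitle

\section{Introduction}

How far must information travel if a network is to satisfy a system of
local constraints?  The question can be made precise in two ways.  One may
count the rounds of communication in an algorithm.  Or one may look only at
the law of the output, and ask that it show no dependence beyond a given
distance.  For classical algorithms the two formulations are different:
Holroyd and Liggett \cite{hl} constructed finitely dependent proper
colorings of $\Z$, which no bounded-range function of i.i.d.\ variables can
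produce.  We show that they are also different for quantum algorithms.

A \df{locally checkable labeling} problem, or \df{LCL} \cite{ns}, is
specified by a degree bound, finite input and output alphabets, and a
finite list of allowed labeled balls of some fixed radius.  An input is any
graph obeying the degree bound, with any input labels on its vertices and
half-edges.  A solution is an output labeling in which every ball is
allowed.

In a \df{quantum algorithm} with $T$ rounds, each vertex starts with its
input, an identifier and the number $n$ of vertices.  It performs local
quantum operations, exchanges quantum messages with its neighbors $T$
times, and then announces its output.  Registers have any finite size.
This is the quantum-LOCAL model.  An \df{entangled} algorithm may in
addition start from an arbitrary joint state of all the vertices.  We allow
this state to depend on the graph, but not on the input labels.

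An \df{outcome} assigns to each $n$-vertex input a law on output labelings.
It is \df{non-signaling} with locality $T$ if its marginal on any set of
vertices is determined by the labeled $T$-neighborhood of that set.  It has
\df{bounded dependence} with locality $T$ if, in addition, its restrictions
to any two sets with disjoint $T$-neighborhoods are independent.  An
entangled $T$-round algorithm gives a non-signaling outcome with locality
$T$, and without prior entanglement the outcome has bounded dependence
\cite{gkm,akbari}.

These two implications have been the standard route to quantum lower
bounds.  It has remained open whether they lose anything asymptotically:
\begin{trivlist}\em\item
Is there an LCL that is harder for bounded-error quantum algorithms than
for outcomes of bounded dependence?  Is there one that is harder for
entangled algorithms than for non-signaling outcomes?
\end{trivlist}

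The natural candidate was coloring.  Starting from \cite{hl}, Akbari et
al.\ \cite{akbari} showed that every LCL of classical complexity
$O(\log^*n)$ has a bounded-dependence solution of constant locality.
Coiteux-Roy et al.\ \cite{exact} proved that quantum algorithms cannot
color cycles in sublinear time \emph{with probability one}, and Gur and Li
\cite{gl} ruled out one-way one-round $4$-coloring.  However, Flin, Li and
Suomela \cite{fls} then solved all these problems in a constant number of
quantum rounds with high probability.  The lower bounds of \cite{fmz} do
not answer the questions either: at bounded degree, $3$-coloring of rooted
trees is covered by \cite{fls}, while $2$-coloring of even cycles needs
linear locality even for non-signaling outcomes \cite{gkm}.  Non-signaling
outcomes are known to beat algorithms \emph{without} prior entanglement,
but only because shared randomness already does so \cite{shared}.

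We answer both questions in the affirmative.

\begin{thm}\label{main}
There exist an LCL and a positive integer $b$ with the following
properties.
\begin{enumerate}[\rm(i)]
\item The problem is solved with probability one by an outcome of bounded
dependence with locality $O(n^{1/(b+1)})$.
\item Every entangled algorithm that solves it with probability greater
than $1/2$ needs $\Omega(n^{1/b})$ rounds.
\end{enumerate}
\end{thm}

The same proof gives an exponential gap along a subsequence.

\begin{cor}\label{often}
There is an LCL for which, along an infinite sequence of values of $n$,
statement {\rm(ii)} holds and {\rm(i)} holds with locality $O(\log n)$.
\end{cor}

Without the independence requirement, we obtain an exponential gap for all
$n$, with a nearly linear lower bound.

\begin{thm}\label{nonsig}
For every $\delta>0$ there is an LCL with the following properties.
\begin{enumerate}[\rm(i)]
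\item It is solved with probability at least $1-1/n$ by a non-signaling
outcome with locality $(\log n)^{O(1)}$.
\item Every entangled algorithm that solves it with probability at least
$19/20$ needs $\Omega(n^{1-\delta})$ rounds.
\end{enumerate}
\end{thm}

By contrast, an LCL with a bounded-dependence solution of locality $T$ can
be solved classically in $\widetilde O(\sqrt{nT})$ rounds \cite{adv}.
Theorem~\ref{nonsig} shows that this fails for non-signaling outcomes, even
if the simulation is allowed to be quantum and entangled.

Our problems involve no promise on the input, but they are constructed for
the purpose.  The outcomes make essential use of the usual conventions that
$n$ is known, and that the non-signaling condition compares graphs with the
same number of vertices \cite{akbari}.  We do not obtain a separation at
constant locality.

Our construction has a parallel in \cite{hl}.  The coloring there is defined on an
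interval from independent colors and a hidden global object, an order of
arrival, conditioned so that no conflict is ever exposed.  The hidden
objects are not consistent between different intervals.  Nevertheless the
visible cylinder probabilities are consistent, and they factorize.  Our
hidden object is a violated equation.  We take an unsatisfiable linear
system, and give every vertex an independent uniformly random assignment
that satisfies all equations but one.  The exceptional equation is the same
for all vertices, and is conditioned to be one that no input asks about.
The vertices display their differences along edges, and the entries
requested by their inputs.  Choosing the exceptional equation requires a
view of the entire graph, but the visible law turns out not to depend on
the choice.

Several ingredients are borrowed.  The linear system is a large
version of the Mermin--Peres square \cite{mermin}, played as a game in the
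manner of \cite{cm}.  We force quantum strategies to commute by asking two
questions at once, as in \cite{ikm}.  The field in Theorem~\ref{nonsig} is
a form of the Sherali--Adams solution for maximum cut from \cite{vk,cmm}.
The reduction to finite alphabets combines the pyramids of \cite{fgks} with
padding and error certificates as in \cite{bbos}.

Section~\ref{networks} introduces problems with long labels, in terms of
which both constructions are simple.  Section~\ref{arrays} treats the
linear system and the associated process.  Theorem~\ref{main} and
Corollary~\ref{often} are proved in Section~\ref{separation}, and
Theorem~\ref{nonsig} in Section~\ref{gaussian}.  The reduction to finite
alphabets is deferred to Section~\ref{pyramids}.

\section{Networks}\label{networks}

A \df{network} is a finite simple graph whose edges are properly colored
with $1,2,3,4$, and whose vertices carry non-empty binary input words.
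Adjacent vertices have words of equal length.  A vertex with an input of
length $s$ is to output a binary word of length $s$.  A \df{word problem}
is given by a one-tape Turing machine, the \df{verifier}, which accepts or
rejects the ball of radius $2$ about a vertex.  The ball is presented as a
string of $s$ symbols, the $i$th of which is the rooted edge-colored ball
decorated with the $i$th input and output bits.  A solution is an output
for which every ball is accepted.

Suppose that the verifier runs in time $O(s^c)$, where $c$ is a positive
integer.  A network is \df{$n$-small} if, for each $s$, it has at most
$n/s^{2c}$ vertices with words of length $s$.  Outcomes on $n$-small
networks, and their localities, are defined just as for $n$-vertex graphs.

\begin{prop}\label{encode}
For every such word problem there are an LCL $\Pi$ and a constant $C$ with
the following properties.
\begin{enumerate}[\rm(i)]
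\item A non-signaling or bounded-dependence outcome on $n$-small networks,
with locality $R$, yields an outcome of the same kind for $\Pi$ on
$n$-vertex graphs.  Its locality is $R+O(\log n)$, and its worst-case
failure probability is no greater.
\item Let $H$ be a network whose words all have length $s$, and let
$n\geq C|H|s^{2c}$.  There is an $n$-vertex input to $\Pi$ containing
disjoint sets, called cells, one for each vertex of $H$.  Distances between
cells are at least those in $H$.  The graph does not depend on the contents
of the input words, and each word affects only the labels in its own cell.
Every solution of $\Pi$ displays a solution for $H$, each output word
appearing in its own cell.
\end{enumerate}
\end{prop}

In both of our word problems, the input of a vertex $v$ includes a
\df{position} $\pi(v)\in\{0,\ldots,r\}$, where $r$ is a function of the
word length.  An edge $uv$ with $\pi(v)=\pi(u)+1\geq2$ is a \df{rail edge}
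if its color is $1$ and $\pi(u)$ is odd, or its color is $2$ and $\pi(u)$
is even.  Each vertex has at most one predecessor and one successor along
rail edges.  Hence these edges partition any network into paths of at most
$r$ vertices, some perhaps trivial, which we call \df{rails}.

Lower bounds will come from games.  Two players, Alice and Bob, share a
quantum state, receive questions $x$ and $y$ respectively, and answer
without communicating.  The \df{entangled value} $\omega^*$ of a game is
the supremum of their winning probabilities.  The following light-cone
argument is standard.

\begin{lemma}\label{cone}
Fix a graph, an entangled $T$-round algorithm, and disjoint vertex sets
$A,B$.  Suppose that the inputs on a set $P$ depend only on $x$, that those
on a set $Q$ depend only on $y$, and that all other inputs within distance
$T$ of $A\cup B$ are fixed.  If the distances $d(P,Q)$, $d(P,B)$ and
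$d(Q,A)$ exceed $2T$, then Alice and Bob can produce the outputs on $A$ and
$B$ respectively, with the correct joint law.
\end{lemma}

\begin{proof}
View the algorithm as a circuit with a gate $(v,i)$ for each vertex $v$ and
time $0\leq i\leq T$.  Discard the gates that are not in the past of the
outputs on $A\cup B$.  Give $(v,i)$ to Alice if $d(v,P)\leq i$, and to Bob
if $d(v,Q)\leq i$.  These two sets of gates are disjoint, and each is
closed under following wires forward, so no wire joins them.  The remaining
gates depend on neither question, and can be applied in advance to prepare
the shared state.  Finally, no output on $A$ comes from a gate of Bob, and
none on $B$ from a gate of Alice.
\end{proof}

\section{Arrays}\label{arrays}

Let $m\geq3$.  An \df{array} is an $m\times m$ matrix over $\F_2$, and a
\df{line} is a row or a column.  To each line we attach an equation: the
first column should sum to $1$, and every other line to $0$.  Adding all
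the equations shows that they have no common solution.

An array is \df{even} if every line sums to $0$.  Let $\mathcal C_i$ be the
set of arrays that satisfy every equation except that of row $i$.  This is
a coset of the space of even arrays.  It contains $\ind_{(i,1)}$, the array
with a single $1$ in position $(i,1)$.

A \df{question} is a set of entries that can be covered by two lines.  For
each question, fix one such covering pair.  An \df{answer} to a question
$q$ is an element of $\F_2^q$ that satisfies the equation of every line
contained in $q$.  In the game $\mathcal G_m$, two lines are chosen
independently and uniformly.  Alice receives their union $q$, and Bob
receives a uniformly random entry $e\in q$.  Alice gives an answer to $q$
and Bob gives a bit, and they win if they agree at $e$.  Write
$\mathcal G_m^K$ for $K$ independent copies played simultaneously, all of
which must be won.

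\begin{prop}\label{game}
There is an integer $\kappa$ such that $\omega^*(\mathcal G_m^K)\leq1/2$
for all $m\geq3$, where $K=m^\kappa$.
\end{prop}

Next we define the process.  Let $H$ be a graph with fewer than $m/2$
vertices, with a question $q_v$ at each vertex.  A line is \df{free} for a
set of vertices if it belongs to none of their covering pairs.  There is
always a free row and a free column.  Choose a row $i$ that is free for all
of $H$, and let $(g_v)$ be independent and uniform on $\mathcal C_i$.  Put
\begin{equation}\label{process}
X_v:=\bigl(\,g_v|_{q_v},\ (g_u+g_v)_{u\sim v}\,\bigr).
\end{equation}

\begin{prop}\label{cylinder}
The process $X$ has the following properties.
\begin{enumerate}[\rm(i)]
\item Each $g_v|_{q_v}$ is an answer to $q_v$, and each $g_u+g_v$ is even.
\item The law of $X$ on a set $A$ depends only on the questions in $A$ and
the edges meeting $A$.  In particular it does not depend on $i$.
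\item The restrictions of $X$ to sets at distance greater than $2$ are
independent.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{cylinder}]
Let $j$ be a column that is free for $H$.  The entry $(i,j)$ lies in no
question, so no question contains row $i$.  Since $\mathcal C_i$ is a
coset, (i) follows.  Statement (iii) holds because $X_v$ involves only the
arrays at $v$ and its neighbors.

For (ii), it suffices to compare two distinct rows $i,i'$ that are both
free for $A$.  Take a column $j$ that is free for $A$, and let
\[
D:=\ind_{(i,j)}+\ind_{(i',j)}.
\]
Adding $D$ changes the sums of rows $i$ and $i'$ and of no other line, so
it is a bijection from $\mathcal C_i$ to $\mathcal C_{i'}$.  Add $D$ to
every $g_v$.  This leaves every $g_u+g_v$ unchanged.  It also leaves the
answers on $A$ unchanged, because $D$ vanishes on the questions there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{game}]
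Consider a strategy for $\mathcal G_m$ that loses with probability
$\epsilon$.  We may assume that the state $\psi$ is pure and the
measurements are projective.  Let $A^q_e$ and $B_e$ be the $\pm1$-valued
observables for Alice's and Bob's bits at $e$.  For fixed $q$ the $A_e^q$
commute.  Their product along a line $L\subseteq q$ is a scalar $\sigma_L$,
equal to $-1$ for the first column and $1$ otherwise.  Each possible pair
$(q,e)$ has probability at least $1/(8m^3)$, so
\[
\|(A^q_e-B_e)\psi\|\leq\eta:=2\sqrt{8m^3\epsilon}.
\]

For a sequence of entries $w=e_1\cdots e_k$, write
$B(w):=B_{e_1}\cdots B_{e_k}$.  Alice's operators commute with Bob's, so
replacing one factor at a time gives
\begin{equation}\label{switch}
\bigl\|B(w)\psi-A^{q_k}_{e_k}\cdots A^{q_1}_{e_1}\psi\bigr\|\leq k\eta,
\end{equation}
for any questions $q_l\ni e_l$ of Alice.  Any two entries lie in a common
question of Alice, as do the entries of any line.  Therefore
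\[
\|(B(ef)-B(fe))\psi\|\leq4\eta,\qquad
\|(B(L)-\sigma_L)\psi\|\leq m\eta.
\]
These relations can also be applied inside a longer sequence.  Indeed,
\eqref{switch} says that $B(v)\psi$ is within $|v|\eta$ of $U\psi$ for a
unitary $U$ of Alice's, and hence
\[
\|(B(uwv)\mp B(uw'v))\psi\|\leq\|(B(w)\mp B(w'))\psi\|+2|v|\eta.
\]
So in a sequence of length at most $m^2$, we may swap two adjacent entries,
or insert or delete a line together with its sign, with error at most
$3m^2\eta$.

Start from the empty sequence, insert all the rows, sort the entries into
columns, and delete all the columns.  This takes at most $m^4$ moves, and
turns $\psi$ into $-\psi$.  Thus $2\leq3m^6\eta$, and
\[
\omega^*(\mathcal G_m)\leq1-m^{-15}/72.
\]
Given the questions, Alice's answer determines Bob's winning answer; that
is, $\mathcal G_m$ is a projection game.  By the theorem of Dinur, Steurer
and Vidick \cite{dsv}, there are absolute constants $c_1,c_2>0$ such that
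every projection game $\mathcal G$ satisfies
\[
\omega^*(\mathcal G^K)\leq
\bigl(1-c_1(1-\omega^*(\mathcal G))^{c_2}\bigr)^{K/2}.
\]
The result follows on taking $\kappa$ large.
\end{proof}

\section{The separation}\label{separation}

\begin{proof}[Proof of Theorem~\ref{main}]
For an integer $t\geq2$, put $m=t^3$ and $K=m^\kappa$.  We define a word
problem on words of length $s=t^a$, where the constant $a$ is large enough
that the data below fit.  For other lengths the verifier always accepts.

The input of $v$ encodes a position in $\{0,\ldots,t\}$ and $K$ questions.
A malformed word is read as position $0$ with empty questions.  Separately
for each of its questions $q_v$, the vertex outputs a vector
$f_v\in\F_2^{q_v}$ and an array $z_{vu}$ for each neighbor $u$.  The
constraints, for each of the $K$ coordinates, are as follows.
\begin{enumerate}[(1)]
\item The vector $f_v$ is an answer to $q_v$.
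\item The array $z_{vu}$ is even, and equals $z_{uv}$.
\item The arrays $z$ sum to zero around every $4$-cycle.
\item If $uv$ is a rail edge, then $f_u+f_v=z_{uv}$ on $q_u\cap q_v$.
\end{enumerate}
These can be verified in time $O(s^c)$ for some $c$.  Let $\Pi$ be the LCL
of Proposition~\ref{encode}, and put $b:=2ac+2$.

We first prove (i).  Consider an $n$-small network.  Vertices with
different values of $t$ lie in different components, so we treat each $t$
separately and independently.  Vertices with other word lengths output
zeros.

Suppose that $t^{b+1}>2n$.  The number of vertices with parameter $t$ is at
most $n/t^{b-2}<m/2$.  On these vertices we use $K$ independent copies of
the process \eqref{process}, with $f_v=g_v|_{q_v}$ and $z_{vu}=g_u+g_v$.
By Proposition~\ref{cylinder}, this satisfies (1)--(4) and has bounded
dependence with constant locality.

Suppose instead that $t^{b+1}\leq2n$.  Set every $z_{vu}$ to zero.  A rail
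has at most $t<m/2$ vertices, so in each coordinate it has a free row and a
free column.  Let $i$ be its first free row, and let each vertex of the
rail answer according to $\ind_{(i,1)}$.  This is a deterministic solution
of locality $O(t)=O(n^{1/(b+1)})$.  Now (i) follows from
Proposition~\ref{encode}(i).

We turn to (ii).  Let $n$ be large, and put
$t:=\lfloor(n/C)^{1/b}\rfloor$.  Let $H$ be the $t\times t$ grid, with
colors $1,2$ alternating horizontally and $3,4$ vertically.  Give the
bottom row the positions $1,\ldots,t$, making it a rail.  Give the other
vertices position $0$ and empty questions.  Draw $(x,y)$ as in
$\mathcal G_m^K$, regarding each of Bob's entries as a one-element
question.  Put $x$ at every vertex of the left half of the rail, and $y$ at
every vertex of the right half.  Since $C|H|s^{2c}=Ct^b\leq n$,
Proposition~\ref{encode}(ii) gives an $n$-vertex input to $\Pi$.

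Let $u$ and $v$ be the left and right ends of the rail.  Let $\gamma$ be
the path from $u$ to $v$ along the other three sides of the grid.  Split it
at the middle of the top side into $\gamma_A$ and $\gamma_B$, assigning
each edge to a half that contains one of its endpoints.  Suppose that an
entangled algorithm runs in $T\leq t/10$ rounds.  Apply Lemma~\ref{cone},
taking $A,B$ to be the unions of the cells on $\gamma_A,\gamma_B$, and
$P,Q$ the unions of the cells of rail vertices within distance $T$ of
$u,v$.  Then Alice and Bob can produce the outputs on $\gamma_A$ and
$\gamma_B$.  In each coordinate they reply with
\[
f_u+\sum_{h\in\gamma_A}z_h\big|_{q_u}
\qquad\text{and}\qquad
f_v+\sum_{h\in\gamma_B}z_h\big|_{q_v}.
\]
(If Alice's reply is not a legal answer, she substitutes one that is.)

Suppose that the algorithm succeeds.  Alice's reply is legal by (1) and
(2).  Bob's entry $e$ belongs to every question on the rail, so (4) and (3)
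give
\[
f_u(e)+f_v(e)=\sum_{h\in\text{rail}}z_h(e)=\sum_{h\in\gamma}z_h(e).
\]
Hence the two replies agree at $e$, in all $K$ coordinates.  By
Proposition~\ref{game}, the success probability averaged over $(x,y)$ is at
most $1/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{often}]
Let $t_1=2$ and $t_{j+1}=2^{t_j}$.  Impose (1)--(4) only when $t$ is one of
the $t_j$, and define $b$ and $C$ as before for this verifier.  Take
$n=\lceil Ct_j^b\rceil$.  The lower bound is unchanged.  For large $j$ we
have $t_j^{b+1}>2n$, so the deterministic solution is needed only for
$t\leq t_{j-1}\leq\log_2n$.
\end{proof}

\section{Gaussian fields}\label{gaussian}

For Theorem~\ref{nonsig} we use a finitely dependent Gaussian field that is
defined consistently on all small subsets of a very large graph, although
it need not exist on the whole graph.  Fix $\theta:=10^{-5}$ and
$\rho:=1-\theta$.

\begin{lemma}\label{psd}
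Let $\Gamma$ be a graph of girth greater than $2L$, and suppose that
$n^5L^2\rho^L\leq\theta$.  Then the kernel
\begin{equation}\label{kernel}
(-\rho)^{d(x,y)}\,\ind[d(x,y)<L]+\theta\,\ind[x=y]
\end{equation}
is positive semidefinite on every set $W$ of at most $n$ vertices.
\end{lemma}

\begin{proof}
Let $F$ be the union of the geodesics of length less than $L$ between
points of $W$, including those of length $0$.  It has at most $n^2L$
vertices.  Declare its edges open independently with probability $\rho$.
By the girth assumption, a path of length at most $L$ is determined by its
endpoints.  So the event $E$ that there is an open path of length $L$ has
probability at most $n^4L^2\rho^L\leq\theta/n$.

Off $E$, the open clusters are trees of diameter less than $L$.  In that
case let $\sigma$ be an independent uniformly random proper $\pm1$-coloring
on each cluster.  On $E$ let $\sigma\equiv0$.  Off $E$, two points
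$x,y\in W$ are in the same cluster exactly when $d(x,y)<L$ and their
geodesic is open.  Therefore $\E\,\sigma_x\sigma_y$ differs from the first
term of \eqref{kernel} by at most $\theta/n$.  The matrix
$(\E\,\sigma_x\sigma_y)$ is positive semidefinite, and the matrix of errors
has norm at most $\theta$.
\end{proof}

We apply this to the graphs of Lubotzky, Phillips and Sarnak \cite{lps}.
Given a prime $p\equiv1\pmod{20}$ and a square root $\iota$ of $-1$ modulo
$p$, they define by explicit matrices a $6$-regular Cayley graph of
$\mathrm{PSL}_2(\F_p)$.  Its girth is at least $2\log_5p$, and all its
eigenvalues lie in $[-2\sqrt5,6]$.  Let $\Gamma_t$ be the disjoint union of
these graphs over all $(p,\iota)$ with $2^t\leq p\leq2^{t+1}$.  It is
non-empty for large $t$, by the prime number theorem for progressions, and
its girth exceeds $2t/3$.  A vertex is named by $p$, $\iota$ and a matrix,
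using $O(t)$ bits.  Validity of names and adjacency can be tested in
polynomial time.

\begin{proof}[Proof of Theorem~\ref{nonsig}]
Fix a large integer $k$.  We define a word problem on words of length
$s=t^2$, for those $t$ that are large enough for the data to fit.  For
other lengths the verifier accepts.  The input of a vertex consists of a
position in $\{0,\ldots,t^k\}$ and the name of a vertex of $\Gamma_t$.
Vertices with malformed words have position $0$.  The output is a string of
$t$ signs.  Across a rail edge we require that
\begin{enumerate}[(1)]
\item if the names are equal, the outputs are equal;
\item if the names are adjacent in $\Gamma_t$, the outputs agree in at most
$t/100$ places.
\end{enumerate}
The verifier runs in time $O(s^c)$, where $c$ does not depend on $k$.  Let
$\Pi$ be the resulting LCL.

For (i), we may assume that $n$ is large.  Consider an $n$-small network,
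and again treat each $t$ independently.  If $t<(\log n)^2$, start each rail
with the all-plus string, and negate the string whenever the name changes.
This is a deterministic solution of locality $O((\log n)^{2k})$.

If $t\geq(\log n)^2$, then Lemma~\ref{psd} applies to $\Gamma_t$ with
$L=\lfloor t/3\rfloor$.  On the set of names that occur in the network,
sample $t$ independent centered Gaussian fields with covariance
\eqref{kernel}.  Each vertex outputs the $t$ signs at its name, or a fixed
string if it has no valid name.  The marginal on any set depends only on
the names in that set, so the outcome is non-signaling.  Constraint (1)
always holds.  For adjacent names, each pair of signs agrees with
probability
\[
\pi^{-1}\arccos\bigl(\rho/(1+\theta)\bigr)<1/200.
\]
By Hoeffding's inequality, (2) fails at a given edge with probability at
most $e^{-t/20000}$.  There are $O(n)$ edges in all, so the total failure
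probability is at most $1/n$.  Proposition~\ref{encode}(i) gives (i).

For (ii), put $t:=\lfloor(n/C)^{1/(k+4c)}\rfloor$, and let $H$ be a single
rail with $t^k$ vertices.  Choose $x$ uniformly in $\Gamma_t$.  With
probability $1/2$ let $y=x$ and $w=1$; otherwise let $y$ be a uniformly
random neighbor of $x$, and $w=-1$.  Give the left half of the rail the
name $x$, and the right half the name $y$.

Suppose that an entangled algorithm solves the corresponding inputs to
$\Pi$ with probability at least $19/20$, in at most $t^k/10$ rounds.  By
Lemma~\ref{cone}, Alice and Bob can produce the outputs at the two ends of
the rail.  Let $\alpha$ and $\beta$ be their signs in a shared uniformly
random place.  Then
\[
\E\,w\alpha\beta\geq0.98\cdot\tfrac{19}{20}-\tfrac1{20}=0.881.
\]
On the other hand, as in Tsirelson's bound \cite{tsirelson}, we have
$\E(\alpha\beta\mid x,y)=\langle u_x,v_y\rangle$, where $u_x$ and $v_y$ are
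obtained by applying the players' observables to a purification of their
state.  These vectors have norm at most $1$.  Writing $M$ for the
transition matrix of simple random walk on $\Gamma_t$, we obtain
\[
\E\,w\alpha\beta
=\tfrac12\,\E\,\bigl\langle u_x,((I-M)v)_x\bigr\rangle
\leq\tfrac12\|I-M\|\leq\tfrac12\bigl(1+\tfrac{\sqrt5}{3}\bigr)<0.873.
\]
This contradiction gives a lower bound of $\Omega(n^{k/(k+4c)})$ rounds.
Choose $k\geq4c/\delta$.
\end{proof}

\section{Pyramids}\label{pyramids}

It remains to prove Proposition~\ref{encode}.  We replace each vertex of a
network by a graph of logarithmic diameter that has room for the
computation of the verifier.

The \df{pyramid} of height $h$ has levels $0,\ldots,h$, where level $j$ is
a $2^j\times2^j$ grid.  We call the grid edges horizontal.  For $j\geq1$,
the vertex $(x,y)$ of level $j$ is also joined to its parent
$(\lfloor x/2\rfloor,\lfloor y/2\rfloor)$ in level $j-1$.  Level $0$ is the
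root, and level $h$ consists of the leaves.  The \df{side} of the pyramid
is $\ell=2^h$, and its \df{base} is the row of leaves with $y=0$.

Let $H$ be a network with words of length $s<2^h$.  Form a graph $G(H,h)$
by taking a pyramid for each vertex of $H$.  For each edge of $H$, join
corresponding vertices of the two pyramids by \df{links} of the same color.
Label each half-edge by its role: parent, one of four children, one of four
horizontal directions, or one of four links.  Write each input word at the
start of the corresponding base, and label all other vertices blank.

Our LCL uses these input labels, and has degree bound $14$.  There is one
further half-edge label, which causes an edge to be ignored in everything
below.

\begin{proof}[Proof of Proposition~\ref{encode}]
Consider an arbitrary input graph $G$ with $n$ vertices.  Call a vertex
\df{good} if its labeled ball of radius $3$ occurs in some $G(H,h)$.  A
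good vertex $v$ has the following properties.
\begin{enumerate}[(a)]
\item At $v$ and at its neighbors, the half-edge labels are distinct, and
are matched correctly at the other ends.  The vertex $v$ has either no
children or four.
\item Its horizontal and link neighbors are leaves if and only if $v$ is.
Its link neighbors are roots if and only if $v$ is.  If $v$ is a root, it
has no horizontal edges.
\item The horizontal edges and links at the children of $v$ are exactly
those dictated by the ones at $v$.
\item Its link neighbors are blank if and only if $v$ is.  If $v$ is on a
base, its label and those of its neighbors are consistent with a non-empty
word followed by blanks.
\end{enumerate}
Call $v$ \df{sound} if it and all its descendants are good.  A \df{cell}
consists of a sound root and its descendants.

We first check that these notions are local.  Suppose that $v$ and its
descendants down to depth $j$ are good.  By induction, using (a)--(c), each
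non-empty generation $i\leq j$ consists of $4^i$ distinct vertices arranged
in a grid, and either all or none of them are leaves.  So if $j>\log_4n$,
the leaves have been reached, and $v$ is sound, with height at most
$\log_4n$.  Thus soundness is determined within distance $O(\log n)$.  The
sound parent of a sound vertex has height greater by one.  Hence, following
parents for $O(\log n)$ steps, we reach either a sound root or an unsound
vertex, and membership of a cell is determined within distance $O(\log n)$
too.

By (b)--(d), each cell is a pyramid with a word on its base.  If its root
has a link of some color, then this link leads to another root, and the
links of that color join the vertices of the cell to the corresponding
descendants of that root.  Those vertices either form a cell with the same
side and word length, or belong to no cell.  The cell has no other links.
Call a cell \df{active} if $\ell>s^c$.  The active cells therefore form a
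network $H(G)$.  It is $n$-small, because cells are disjoint and an active
cell has more than $s^{2c}$ vertices.

We now define $\Pi$.  Every vertex outputs one of three flags: \emph{ok},
\emph{error} or \emph{excused}.  A vertex that is not good must output
\emph{error}.  A good vertex may output \emph{error} only if one of its
children does.  It may output \emph{excused} only if it has a parent whose
flag is \emph{error} or \emph{excused}.

Modify the verifier so that it waits for at least $s^c$ steps before
starting, while still finishing in time $O(s^c)$.  Each base vertex flagged
\emph{ok} outputs a bit.  Each leaf flagged \emph{ok} outputs a symbol of
the machine's computation table, with $(x,y)$ describing tape square $x$ at
time $y$.  The table is constrained as follows.  At a blank base vertex the
tape is blank.  At any other base vertex, the tape symbol is the ball of
radius $2$ about that vertex in the graph of links between \emph{ok}
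vertices, decorated with input and output bits.  The head starts at the
first vertex of the base.  Each subsequent row follows from the previous
one by the transition rule, and the rejecting state must not appear.  All
these constraints have bounded radius and finite alphabets.  There are only
$\ell$ rows, so the head cannot leave the table.

To prove (i), flag the unsound vertices \emph{error}, the vertices in cells
\emph{ok}, and all others \emph{excused}.  This obeys the rules for flags.
Sample the given outcome on $H(G)$, and write the output words on the bases
of the active cells.  Set all other output bits to zero, and fill in the
tables.  In an inactive cell the machine has no time to reject.  In an
active cell it does not reject if the sampled output solves $H(G)$.

The output of any vertex is now a function of its $O(\log n)$-neighborhood
and, if it is in an active cell, of the sampled words within distance $2$
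of that cell.  The $R$-neighborhood of a cell in $H(G)$ is determined by
the $(R+O(\log n))$-neighborhood of any of its vertices.  So the
non-signaling property is inherited.  Independence is inherited too, since
vertices at distance $d$ in $G$ can only lie in cells at distance at least
$d-O(\log n)$ in $H(G)$.

To prove (ii), take $G(H,h)$, where $2^h$ is the least power of two
exceeding the time bound of the modified machine.  This graph has
$O(|H|s^{2c})$ vertices.  Bring the total to $n$ by attaching a path of
ignored edges.  All vertices of $G(H,h)$ are good.  So in any solution none
of them is flagged \emph{error}, by induction from the leaves, and none is
\emph{excused}, by induction from the roots.  Each table therefore records
a complete accepting computation, and the words on the bases solve $H$.
The other assertions are immediate from the construction.
\end{proof}

\section*{Open Problems}

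\begin{enumerate}[\rm(i)]
\item Is there an LCL that has a bounded-dependence solution of constant
locality, but no constant-round quantum algorithm that succeeds with high
probability?
\item Can the exponential gap in Corollary~\ref{often} hold for all $n$?
\item Does a standard problem, such as sinkless orientation, separate
quantum algorithms from outcomes of bounded dependence?
\end{enumerate}

\end{document}
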